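\documentclass[12pt,reqno]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\let\div\relax\let\Re\relax\let\Im\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\err}{err}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*}

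\title[Spontaneous stochasticity in 2D]{Spontaneous stochasticity for the 2D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an initial velocity of size $1/|x|$ from which the unforced 2D Navier--Stokes equations have a continuum of solutions, and we prove that these solutions carry a canonical probability measure. Every spatially smooth additive white noise which strains the fluid at the origin restores uniqueness in law. As the noise is switched off, the law converges to this measure, which has no atoms and does not depend on the noise.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Navier--Stokes equations
\begin{equation}\label{NS}\tag{NS}
\p_tu+u\cdot\nabla u+\nabla p=\Delta u+\p_tW,\qquad \div u=0,\qquad u(0)=u_0
\end{equation}
in $\R^2$. Here $W$ is either zero or a Wiener process. For data of finite energy the solution is unique. The equations are invariant under
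\begin{equation}\label{scaling}
u_\ell(x,t)=\frac1\ell\,u\Big(\frac x\ell,\frac t{\ell^2}\Big),\qquad \ell>0,
\end{equation}
with $W$ rescaled like $u$. Data obeying the scale-invariant bound $|u_0|\les1/|x|$ miss finite local energy by a logarithm. Albritton, Guillod, Korobkov and Ren \cite{AGKR} constructed self-similar solutions for all H\"older continuous $-1$--homogeneous data; see also \cite{GLX}. They also found numerically that one such datum can have three solutions, in agreement with the scenario of Jia and \v Sver\'ak \cite{JS,GS}. In 3D, non-uniqueness at the same borderline now has several proofs \cite{HWY,HQSZ,BCL,CIJP}.

This raises the question of what the equations predict from such a datum. An answer going back to Lorenz \cite{Lor} is known as \emph{spontaneous stochasticity}; see \cite{BMEG,MM}. Arbitrarily weak noise should reach the large scales in finite time. The outcome should stay random as the noise vanishes, with statistics that do not depend on the noise. The datum would then determine a probability measure on solutions. We prove that this happens for \eqref{NS}.

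\subsection{Main results}
By a \emph{solution} on $(0,1]$ we mean a field which is a Leray solution for positive times, attains $u_0$ weakly, and satisfies
\[
u-e^{t\Delta}u_0\in L^\infty(0,1;L^2).
\]
No smallness or symmetry is required; see Section~\ref{sec:setup}. A \emph{noise} is a Wiener process $W$ with values in the divergence-free subspace $H^6_\sigma$ of $H^6(\R^2)$. Its strain at the origin is
\begin{equation}\label{strain}
\E(t)=\Big(\p_1W_1-\frac i2(\p_1W_2+\p_2W_1)\Big)(0,t).
\end{equation}
The noise is \emph{straining} if $\E$ is not almost surely zero. For example, one may multiply a single real Brownian motion by any fixed field in $H^6_\sigma$ whose symmetric gradient does not vanish at $0$. A \emph{random solution} consists of a filtered probability space, a Wiener process $W$ for that filtration with the prescribed covariance, and an adapted process $u$ which is almost surely a solution.

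The first question is whether noise regularizes the problem.
\begin{quote}
\textbf{(Q1)} If the unforced problem has many solutions, can the noisy problem have a unique law?
\end{quote}

\begin{theorem}\label{thm1}
There is a divergence-free $u_0\in C^\infty(\R^2\setminus\{0\})$, with
\begin{equation}\label{u0}
|\nabla^nu_0(x)|\les_{n,m}|x|^{-1-n}\langle x\rangle^{-m}\qquad\text{for all }n,m\ge0,
\end{equation}
such that, for every straining noise, \eqref{NS} has a random solution and the joint law of $(u,W)$ is unique.
\end{theorem}

The main question concerns the zero-noise limit.
\begin{quote}
\textbf{(Q2)} Does the law converge when the noise is switched off? Is the limit random, and is it universal?
\end{quote}

\begin{theorem}\label{thm2}
The datum in Theorem~\ref{thm1} can be chosen so that there is a probability measure $\mu$ on $L^2(\R^2\times(0,1))$ with the following properties.
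\begin{enumerate}[label=(\roman*)]
\item For every straining noise $W$, and any random solutions $u^\ve$ driven by $\ve W$,
\[
\Law(u^\ve)\longrightarrow\mu\qquad\text{weakly as }\ve\to0 .
\]
\item The measure $\mu$ has no atoms. Its support is exactly the set of all solutions with datum $u_0$ and $W=0$. This set is compact and connected.
\end{enumerate}
\end{theorem}

Thus vanishing noise rules out none of the deterministic solutions, but it determines their statistics. No subsequence is needed. The result can also be stated entirely in terms of well-posed problems. Write
\[
\|a\|_\D=\sup_{x\ne0}\,\langle x\rangle^4\big(|x||a(x)|+|x|^2|\nabla a(x)|\big).
\]

\begin{corollary}\label{cor}
Let $u_0^\delta\in L^2_\sigma$ be bounded in $\D$ and converge to $u_0$ in $L^1$; for instance, $u_0^\delta=e^{\delta\Delta}u_0$. Let $u^{\ve,\delta}$ be the Leray solution with datum $u_0^\delta$ and straining noise $\ve W$. Then
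\[
\lim_{\ve\to0}\lim_{\delta\to0}\Law(u^{\ve,\delta})=\mu\qquad\text{on }L^2(0,1;L^2_{\rm loc}).
\]
\end{corollary}

These are results about one specially built datum. It is not homogeneous, so we do not prove the bifurcation observed in \cite{AGKR}. Its energy is necessarily infinite, and we make no claim about 3D Leray--Hopf solutions or about spatially rough noise.

\subsection{Strategy}
Radial vortices solve \eqref{NS} by solving the heat equation, so they can be superposed exactly. Our datum is a sum of concentric vortices at scales tending to zero, plus very small non-radial terms. It is arranged to carry out a computation which starts at $t=0^+$ and moves from small scales to large ones.

\emph{Amplification.} We first build a geometric stack of vortices, called a \emph{tower}, whose linearization has a single dominant complex mode. This mode grows like $t^{s/2}$, and $s$ can be approximately prescribed. Its amplitude $z\in\C$ labels a family of solutions. Seen from much larger scales, the solution with label $z$ acts as a point quadrupole of strength $F(z)$, which excites the next tower.

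\emph{Folding.} We know little about $F$ except that $DF(0)\neq0$ and that $F$ grows sublinearly. This is enough. The relative sizes of the towers and the small non-radial terms let us compose $F$ with any complex affine map. Such compositions approximate $z\mapsto\cos(K\Re z)$ for every $K$.

\emph{Detecting the noise.} At length $\ell$, the strain of a smooth noise has dimensionless size $\ell^3$. A tower with $s<2$ is insensitive to it, and we call such a tower a \emph{relay}. A tower with $3<s<4$ amplifies the noise but not the deterministic influence of the larger scales, which has size $\ell^4$. We call it an \emph{antenna}.

\emph{Controlling all solutions.} An a priori estimate bounds the quadrupole that \emph{any} solution can send into an antenna. As a result, every solution is described by numbers $x_n\in[-1,1]$ satisfying
\begin{equation}\label{scheme}
x_n\approx\cos\big(K_n(c_n\Phi(x_{n+1})+\ve\xi_n)\big),\qquad K_n\to\infty .
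\end{equation}
Larger $n$ means smaller scales. Here $\Phi$ is a fixed increasing function, the $c_n\ge1$ are bounded, and the $\xi_n$ are independent Gaussians. Once $\ve K_n\gg1$, the variable $x_n$ has nearly the arcsine law, whatever happened earlier. The remaining steps preserve this law even if they see no noise. This is the source of universality.

\subsection{Comparison with existing literature}

\subsubsection{Non-uniqueness}
The use of unstable vortices goes back to Vishik \cite{Vis} and to Albritton, Bru\`e and Colombo \cite{ABC}, who work with a force. Cascades from critical data appear in \cite{CP,CDP}. The closest construction to ours is that of Hou, Qin, Song and Zhang \cite{HQSZ} in 3D. They also stack Gaussian swirls and pass a signal outwards through the time-integrated Reynolds stress; their instability is centrifugal and has no planar analogue. Buckmaster, Coiculescu and Li \cite{BCL} use an unstable Floquet mode of a discretely self-similar 3D flow. For the unforced 2D Euler equations, unstable radial vortices are used in \cite{Coi,HQSZ2}. Those works exhibit several solutions. Our problem requires control of all solutions, with and without noise.

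\subsubsection{Selection by noise}
Random zero-noise limits are known for ODEs \cite{BB,DMR}, for linear transport \cite{AF,LR}, and for lattice models \cite{MR}. The idea that chaos across scales makes the limit universal is taken from Drivas, Mailybaev and Raibekas \cite{DMR,MR}. The uniqueness in law in \eqref{scheme} has the same cause as in Tsirelson's example \cite{Ts}. We know of no earlier proof that the Navier--Stokes equations at fixed viscosity have a non-deterministic zero-noise limit which is independent of the noise.

\subsubsection{Tools}
Our solution class is a planar version of Calder\'on's splitting \cite{Cal,BSS}. Section~\ref{sec:apriori} uses Schonbek's Fourier splitting \cite{Sch}. The role of $\iint u\otimes u$ in the long-time behavior is classical \cite{MS}. The instability of the Gaussian swirl is known numerically \cite{GM}; we prove what we need by hand.

\subsection{Notations}
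We write $\|\cdot\|_p$ for $L^p(\R^2)$ norms, $\langle v,w\rangle=\int v\cdot w$ without conjugation, $\PP$ for the Leray projector, and $v^\dagger=v_1-iv_2$. Polar coordinates are $(r,\theta)$, and $\Delta_d=\p_r^2+\frac{d-1}r\p_r$. A vector field is \emph{radial} if it has the form $\Omega(r)x^\perp$. The rescaling \eqref{scaling} is also applied to time-independent fields, and it preserves their $L^2$ norm. We put
\[
d(u,u')=\|u-u'\|_{L^2(\R^2\times(0,1))}.
\]
Finally, $\mathsf W$ is the $1$--Wasserstein distance for a metric truncated at $1$. It metrizes weak convergence.

\section{Functional set-up}\label{sec:setup}

A \emph{path} is an element $W$ of $C([0,1];H^6_\sigma)$ with $W(0)=0$, and $\|W\|$ is its norm. A solution with divergence-free datum $u_0\in\D$ and path $W$ is a field
\[
u\in C((0,1];L^2_\sigma)\cap L^2_{\rm loc}((0,1];H^1),\qquad u-e^{t\Delta}u_0\in L^\infty(0,1;L^2),
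\]
such that $u(t)=u_0+W(t)+\int_0^t(\Delta u-\PP\div u\otimes u)$ in $H^{-3}$. Until Section~\ref{sec:final} everything is deterministic.

We use the standard 2D theory freely. In particular, a Schwartz datum $a$ has a regular solution $U[a,W]\in C([0,1];H^5)$, which is bounded and Lipschitz in $W$ on bounded sets of paths. Regular solutions also depend continuously on the datum in $W^{4,4}$ and on the path in $W^{5,4}$. If $u$ and $U$ have the same path, then $v=u-U$ solves
\begin{equation}\label{NSU}
\p_tv+\PP(v\cdot\nabla v+U\cdot\nabla v+v\cdot\nabla U)=\Delta v .
\end{equation}
We call $U$ the \emph{ambient flow}. Our building block is the following.

\begin{proposition}\label{prop:V}
Every open interval in $(1,\infty)$ contains an $s$ with the following property. There are $\lambda>1$, $\beta\in\C$ with $|\beta|=\lambda^s$, and a radial Schwartz field $b$, such that the solutions
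\[
V=e^{t\Delta}\sum_{j\in\mathbb Z}b_{\lambda^j},\qquad V^\flat=e^{t\Delta}\sum_{j\le0}b_{\lambda^j}
\]
and the propagators $S,S^\flat$ of the linearizations around them satisfy:
\begin{enumerate}[label=(\alph*)]
\item There are a complex solution $E(t)\in L^2$ of the linearization around $V$, with vorticity in the angular mode $e^{2i\theta}$, and a solution $\phi(t)\in L^2$ of its adjoint, such that $E(\lambda^2t)=\beta E(t)_\lambda\ne0$ and $\phi(\lambda^2t)=\beta^{-1}\phi(t)_\lambda$. For some $\vartheta>0$ and all $t'\le t$,
\begin{equation}\label{floquet}
\big\|S(t,t')w-\Re\big(\langle\phi(t'),w\rangle E(t)\big)\big\|_2\les(t/t')^{s/2-\vartheta}\|w\|_2 .
\end{equation}
\item $\phi=-\frac1\pi\nabla^\perp(Zr^2e^{-2i\theta})$, where $Z(r,t)$ is smooth and $Z(0,1)=1$.
\item The limit $w(t)=\lim_{t'\to0}S^\flat(t,t')\Re E(t')$ exists at the level of vorticities in distributions, and $\int_0^\infty\!\int (V^\flat)^\dagger w^\dagger\,dx\,dt\ne0$.
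\item Suppose that $s>3$. There is a continuous function $\chi$ with $\chi(\lambda^2t)=\beta^{-1}\chi(t)$, whose values span $\C$ over $\R$, such that
\[
\langle\phi(t),Ax\cdot\nabla V^\flat+AV^\flat\rangle=\E_A\big(\chi(t)+O(t^{1-s/2})\big),\qquad t\le1,
\]
for all traceless real matrices $A$. Here $\E_A=A_{11}-\frac i2(A_{12}+A_{21})$.
\end{enumerate}
\end{proposition}

We call $V^\flat$ a tower. We fix a \emph{relay}, with $s\in(1,2)$, and an \emph{antenna}, with $s\in(3.4,3.6)$. We may decrease $\vartheta$ at will. The difference $V-V^\flat$ is bounded in every $W^{n,4}$, and
\begin{equation}\label{tower}
|\nabla^nV^\flat(x,t)|\les_{n,m}(|x|+\sqrt t)^{-1-n}\langle x\rangle^{-m},\qquad t\le2 .
\end{equation}
By density, we can fix a two-dimensional real space of divergence-free fields in $C_c^\infty(\R^2\setminus\{0\})$ which is mapped onto $\C$ by the relay's functional $\langle\phi(1),\cdot\rangle$. Its elements are called \emph{seeds}.

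A \emph{block} with outer scale $h$ and inner scale $\ell h$ is a field $(V^\flat(\ell^2)+\varphi_\ell)_h$. Here $V^\flat$ is one of the two towers, $\ell=\lambda^{-k}$ with $k\ge1$, and $\varphi$ is a seed of norm at most one. A \emph{configuration} is a triple $(a,h,\iota)$, where $\iota$ is an invertible complex affine map of $\C$ and $a$ is a finite, possibly empty, sum of blocks with scales
\[
1\ge h_1>\ell_1h_1\ge2h_2>2\ell_2h_2\ge4h_3>\cdots .
\]
We require $0<h\le1$, and that $h$ be at most half of the last inner scale. The datum of the configuration is $a+V^\flat(0)_h$, where $V^\flat$ is the relay. In Section~\ref{sec:tower} we attach to it a family of solutions $u^z[W]$, $z\in\C$. This family is injective in $z$, and uniformly continuous for $d$ on bounded sets of $(z,W)$. The map $\iota$ only fixes the parametrization.

A \emph{refinement} is obtained by appending blocks of outer scale at most $h$ and choosing a new $\tilde h\le h$ and a new $\tilde\iota$. Summing \eqref{tower} over the scales shows that any finite or infinite sum $c$ of nested blocks of outer scale at most $h$ obeys \eqref{u0}, and that
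\begin{equation}\label{blocks}
\|c_{1/h}\|_\D\le N_0
\end{equation}
with an absolute constant $N_0$. The data of configurations are likewise uniformly bounded in $\D$.

The theorems follow from the next two propositions. Let $\mathcal G(N,\tau)$ be the set of paths such that
\[
\|W\|\le N,\qquad\|W(t)\|_{H^6}\le N\sqrt\tau\max\big((t/\tau)^{2/5},(t/\tau)^{3/5}\big)\quad(0\le t\le1).
\]

\begin{proposition}\label{prop:fold}
Given $K,R,N,\eta>0$, every configuration has a refinement whose family $\tilde u^z$ satisfies
\[
d\big(\tilde u^z[W],u^{\cos(K\Re z)}[W]\big)\le\eta\qquad\text{for }|z|\le R,\ \|W\|\le N .
\]
\end{proposition}

\begin{proposition}\label{prop:ant}
There are $\Phi\in C^1([-1,1])$ with $\Phi'>0$, a constant $C_0$, and numbers $R(N)$ with the following property. Given a configuration, $N\ge N_0$ and $0<\eta<1$, there are
\begin{itemize}
\item a refinement $(\tilde a,\tilde h,\tilde\iota)$, with family $\tilde u^z$,
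\item numbers $L\ge N$ and $\tau>0$ with $NL\sqrt\tau\le\eta$ and $L\tau\le\eta$,
\item $\kappa\in\C$ with $1\le|\kappa|\le C_0$, and a bounded real-linear map $\Psi:L^2\to\C$,
\end{itemize}
such that the quantities
\[
q(u)=\Psi\big(u(\tau)-U[\tilde a,W](\tau)\big),\qquad
\xi=-\kappa\int_{1/L}^L\chi(1+t)\,\frac{\E(\tau t)-\E(\tau/L)}{\sqrt\tau}\,dt
\]
satisfy the following for every $W\in\mathcal G(N,\tau)$.
\begin{enumerate}[label=(\roman*)]
\item Let $u$ be any solution with datum $\tilde a+c$, where $\|c_{1/\tilde h}\|_\D\le N$. Then $|q(u)+\xi|\le R(N)$ and $d(u,u^{q(u)+\xi}[W])\le\eta$.
\item $\big|\Re q(\tilde u^x[W])-|\kappa|\Phi(x)\big|\le\eta$ for all $x\in[-1,1]$.
\end{enumerate}
\end{proposition}

It is essential that $R(N)$ depends neither on the configuration nor on $\eta$. We prove Proposition~\ref{prop:V} in Section~\ref{sec:V}, Propositions~\ref{prop:fold} and~\ref{prop:ant} in Sections~\ref{sec:apriori}--\ref{sec:key}, and the theorems in Section~\ref{sec:final}.

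\section{An unstable radial solution}\label{sec:V}

A radial heat flow $\Omega x^\perp$ satisfies $\p_t\Omega=\Delta_4\Omega$, and the gradient of its vorticity is $x\,\p_t\Omega$. The linearized vorticity equation is therefore
\begin{equation}\label{lin}
\p_t\omega=\Delta\omega-\Omega\p_\theta\omega+\mathcal K\omega,\qquad\mathcal K=(\p_t\Omega)\,\p_\theta\Delta^{-1}.
\end{equation}
It preserves angular modes. For $\omega=\Re(r^2e^{2i\theta}f(r))$ it becomes a radial equation in $\R^6$:
\[
\p_tf=\Delta_6f+\N f,\qquad \N f=-2i\Omega f+2i(\p_t\Omega)\Delta_6^{-1}f .
\]
We study this equation in $Y=L^1(r^5dr)$, with the pairing $(\zeta,f)=\int\zeta fr^5dr$ and the mass $\mathsf m(f)=(1,f)$. The explicit Green function gives
\begin{equation}\label{green}
4|\Delta_6^{-1}f(r)|\le\min\Big(r^{-4}\|f\|_Y,\int_0^\infty|f|\,r\,dr\Big).
\end{equation}
Hence $\|\N\|\les\|\Omega\|_\infty+\int|\p_t\Omega|r\,dr$. The other modes are treated in the space $Y'$ of $L^{4/3}$ vorticities without modes $\pm2$, on which $\|\mathcal K\|\les\|x\,\p_t\Omega\|_2$. Without the term $\mathcal K$, equation \eqref{lin} generates contractions of both spaces. We denote its full propagator by $\U(t,t')$.

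\subsection{The Gaussian swirl}
Let $\varrho=r^2/4$, $\Omega_E=e^{-\varrho}$ and $D=\Delta_4\Omega_E=(\varrho-2)e^{-\varrho}$. The linearized Euler operator is $\mathcal L=-\Omega_E\p_\theta+\mathcal K_E$, where $\mathcal K_E=D\p_\theta\Delta^{-1}$.

\begin{lemma}\label{lem:euler}
On $Y'$ we have $\|e^{\varsigma\mathcal L}\|\le e^{o(\varsigma)}$ as $\varsigma\to\infty$. There is $\Lambda$ with $\Re\Lambda>0$ and $\Im\Lambda\ne0$ such that, on $Y$, $e^{-\Lambda\varsigma}e^{\varsigma\mathcal L}$ converges in norm to a rank-one projection $P=f_E\otimes\zeta_E$. Here $\zeta_E$ is continuous and vanishes at infinity, and
\[
\zeta_E(0)=1,\qquad\mathsf m(f_E)\ne0,\qquad(\zeta_E,D)\ne0 .
\]
\end{lemma}

\begin{proof}
On both spaces $\mathcal L$ is a compact perturbation of the generator of a group of isometries. It therefore suffices to find the eigenvalues with positive real part \cite[Chapters IV--V]{EN}. In the mode $m\neq0$ they have the form $-imc$ with $\Im c\ne0$, and the stream function is smooth, decays, and solves
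\begin{equation}\label{ray}
(\Omega_E-c)\Delta\psi=D\psi .
\end{equation}
For $|m|=1$ the regular solution is $r(\Omega_E-c)$, which does not decay. Put
\[
c_*=e^{-2},\qquad Q=-\frac D{\Omega_E-c_*}=\frac{\varrho-2}{e^{\varrho-2}-1}>0 .
\]
With $y=\varrho-2$ we have $r^2Q=8(y+y^2/2)/(e^y-1)\le8$. Testing \eqref{ray} gives
\[
\int|\nabla\psi|^2=\int Q\,\frac{(\Omega_E-c_*)(\Omega_E-\bar c)}{|\Omega_E-c|^2}|\psi|^2 .
\]
The imaginary part shows that $\bar c$ may be replaced by any constant in the numerator. The choice $2\Re c-c_*$ makes the fraction at most one. Hence $m^2\le8$, which proves the claim on $Y'$.

Let $m=2$. On $L^2(Q^{-1}d\varrho)$, the operator $B=1+Q\Delta^{-1}$ is self-adjoint and $B-1$ is compact. Moreover, $\mathcal L=-2i(A+c_*)$ with $A=(\Omega_E-c_*)B$. For real $c$, the function $r|\Omega_E-c|$ is a positive solution of the $m=1$ equation away from the critical radius, where $\Omega_E=c$. The ground state substitution yields
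\begin{equation}\label{ground}
\int|\nabla\psi|^2+\frac D{\Omega_E-c}|\psi|^2\ge3\int\frac{|\psi|^2}{r^2}
\end{equation}
for $\psi$ in the mode $2$ which vanish at the critical radius, if there is one. Taking $c=c_*$, we see that $B$ has at most one non-positive eigenvalue, counted with multiplicity.

It does have a negative one. The kernel of $-\Delta^{-1}$ with respect to $d\varrho$ is $\min(\varrho,\varrho')/(2\max(\varrho,\varrho'))$, and $Q^{-1}=\int_0^1e^{t(\varrho-2)}dt$. For $\omega=\varrho e^{-\varrho}$ this gives
\[
(B\omega,\omega)=\int_0^1\frac{2e^{-2t}}{(2-t)^3}\,dt-\frac14\le\frac14\Big(\frac14+\frac{32}{27e}+\frac2{e^2}\Big)-\frac14<0,
\]
by the trapezoid rule for a convex function. Thus $B$ is invertible and has exactly one negative direction, while $BA$ is self-adjoint. Under these conditions Pontryagin's theorem \cite[Chapter IX]{Bog} says that $A$ has an eigenvalue, and that its eigenvalues in the open upper half-plane have total algebraic multiplicity at most one.

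There is no real eigenvalue $c-c_*$. For $c=c_*$ this holds because $B$ is invertible. For other $c$, the vorticity is square integrable only if $\psi$ vanishes at the critical radius, and then \eqref{ray} contradicts \eqref{ground}. Since $A$ is real, it has exactly one eigenvalue with $\Im c>0$, and this eigenvalue is simple. The same is true in $Y$, because the root vectors there are smooth and have the Gaussian decay of $D$.

Put $\Lambda=-2ic$. With $\varphi=\psi/(r(\Omega_E-c))$, equation \eqref{ray} gives
\[
\int(\Omega_E-c)^2\big(r^3|\varphi'|^2+3r|\varphi|^2\big)\,dr=0,
\]
and the imaginary part shows that $\Re c>0$. Write $\psi=r^2g$. Then $\zeta_E$ is a multiple of $g/(\Omega_E-c)$, and $f_E$ is a multiple of $D\zeta_E=\text{const}\cdot\Delta_6g$. If $g(0)=0$ or $\mathsf m(f_E)=0$, then $g$ solves a homogeneous Volterra equation starting from $0$ or from $\infty$, and so vanishes.
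\end{proof}

\begin{lemma}\label{lem:step}
Consider $\p_\varsigma\omega=\nu\Delta\omega-\tilde\Omega\p_\theta\omega+\tilde{\mathcal K}\omega$ on a fixed time interval, in $Y$ or $Y'$. Suppose that $\nu\to0$, that $\tilde\Omega\to\Omega_E$ uniformly, and that $\tilde{\mathcal K}\to\mathcal K_E$ in norm, uniformly in time. Then the propagator converges strongly to $e^{\varsigma\mathcal L}$, and is eventually within $3$ of it in norm.
\end{lemma}

\begin{proof}
Expand both propagators in Dyson series in the non-local term. The terms of order zero are contractions, so they differ by at most $2$. They converge strongly, as one checks on smooth data. So do their adjoints, on $L^4$ in the case of $Y'$ and on $C_0$ in the case of $Y$. Since $\mathcal K_E$ is compact and its adjoint takes values in these spaces, every further term converges in norm. The series converge uniformly.
\end{proof}

\subsection{One vortex}
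Let $G=t^{-2}e^{-r^2/4t}$. We call a solution of $\p_t\Omega=\Delta_4\Omega$ \emph{admissible} if
\begin{align*}
|\Omega-G|+|\p_t(\Omega-G)|&\les e^{-r^2/C}&&(t\le1),\\
|\Omega|+t|\p_t\Omega|&\les t^{-4}e^{-r^2/Ct}&&(t\ge1).
\end{align*}
For such a profile,
\begin{equation}\label{adm}
\|\Omega\|_\infty+\int|\p_t\Omega|r\,dr+\|x\,\p_t\Omega\|_2\les t^{-2}\langle t\rangle^{-2},\qquad\|\p_t\Omega\|_Y\les\langle t\rangle^{-2}.
\end{equation}
Hence $\zeta(t)=\lim_{T\to\infty}\U(T,t)^*1$ exists, and $(\zeta,f)$ is the final mass of a solution $f$.

\begin{lemma}\label{lem:one}
For admissible $\Omega$ there are a solution $f_*$ on $(0,\infty)$ and an increasing bounded function $0<\gamma(t)\les e^{-c/t}$ such that $\mathsf m(f_*(t))\not\equiv0$ and
\begin{equation}\label{gamma}
\|f_*(t)\|_Y\les\gamma(t),\qquad\|\U(t,t')\|_Y\les\frac{\gamma(t)}{\gamma(t')},\qquad\int_R^\infty|f_*|r^5dr\les e^{-R^2/C\langle t\rangle}.
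\end{equation}
If $f_*$ can be normalized so that $(\zeta,f_*)=1$, then, as $t'\to0$,
\begin{equation}\label{rankone}
\begin{gathered}
|\zeta(0,t')|\approx1/\gamma(t'),\qquad\zeta(t')=\zeta(0,t')\big(\zeta_E(\cdot/\sqrt{t'})+o(1)\big)\ \text{ in }L^\infty,\\
\U(t,t')=f_*(t)\otimes\zeta(t')+o(1/\gamma(t'))\quad\text{uniformly in }t\ge1 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta_t$ be the dilation by $\sqrt t$, normalized to be an isometry of $Y$. Near time $t$, measure lengths in units of $\sqrt t$ and time in units of $t^2$. Then Lemma~\ref{lem:step} applies with $\nu=t$. Given $\epsilon>0$, take $\varsigma_0$ large and then $t$ small. For $\varsigma\in[\varsigma_0,2\varsigma_0]$ we obtain
\[
\big\|e^{-\Lambda\varsigma}\,\Theta_{t+\varsigma t^2}^{-1}\,\U(t+\varsigma t^2,t)\,\Theta_t-P\big\|\le\epsilon .
\]
An operator this close to $P$ has the following elementary properties.
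\begin{itemize}
\item It maps the cone $\{\|f-Pf\|\le\|Pf\|\}$ into the cone $\{\|f-Pf\|\le C\epsilon\|Pf\|\}$.
\item It induces a $C\epsilon$--contraction of the section $\{Pf=f_E\}$ of the cone. It multiplies $Pf$ by a factor $1+O(\epsilon)$ which is Lipschitz on this section.
\item It multiplies the norm of a vector by at most $C\epsilon$ if the image lies outside the cone.
\end{itemize}
The same holds for the adjoints.

The first two properties give a solution $f_*$ which lies in the cone for all small $t$. They also show that all solutions in the cone grow at the same rate, up to a constant factor. Every vector is a difference of two vectors of comparable norm in the cone. With \eqref{adm}, this proves the first two bounds in \eqref{gamma}, where $\gamma\approx\|f_*\|$ for small $t$ and $\gamma$ is constant afterwards. The third bound follows from $f_*(t)=\int_0^te^{(t-t')\Delta_6}\N f_*\,dt'$. For small $\epsilon$ and $t$, we have $\mathsf m(f_*(t))\ne0$ because $\mathsf m(f_E)\ne0$.

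If $\zeta$ never entered the dual cone as $t\to0$, the third property would give $(\zeta,f_*)=0$. So it enters the cone and stays there. As $\epsilon$ is arbitrary, the first line of \eqref{rankone} follows. For small $t$ the invariant hyperplane $\ker\zeta(t)$ then avoids the cone, and the third property gives the second line.
\end{proof}

The condition $(\zeta,f_*)\ne0$ says that the instability leaves a quadrupole behind. We enforce it by adding a distant ring.

\begin{lemma}\label{lem:ring}
There is an admissible profile $\Omega_*$ with $(\zeta,f_*)\ne0$.
\end{lemma}

\begin{proof}
Let $\N_0,\U,f_*,\zeta,\gamma$ refer to the admissible profile $\Omega_0=G(t)-2G(t+1)+G(t+2)$. By \eqref{green} and \eqref{adm}, $|\N_0^*\zeta|\les\gamma^{-1}\langle t\rangle^{-2}r^{-4}$. Since $r^{-4}$ is superharmonic in $\R^6$,
\begin{equation}\label{zeta1}
|\zeta(r,t)-1|\les\gamma(t)^{-1}\langle r\rangle^{-4}.
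\end{equation}
Fix a real $H_0\in C_c^\infty(\R)$ and a large $R$. Let $H$ solve $\p_tH=\Delta_4H$ with $H(r,0)=H_0(r-R)$. Uniformly in $R$,
\begin{equation}\label{H}
|\nabla^jH|\les\langle t\rangle^{-(j+1)/2}e^{-(r-R)^2/C\langle t\rangle}.
\end{equation}
Let $\N_1$ be the operator associated with $\Omega_1=\Delta_4^2H$, so that $\|\N_1\|\les R\langle t\rangle^{-5/2}$. The profile $\Omega_0+\epsilon\Omega_1$ is admissible. By \eqref{gamma}, its distinguished solution is given by the Dyson series in $\epsilon\N_1$ which starts from $f_*$. The final mass is an entire function of $\epsilon$. Its coefficient of $\epsilon^2$ is
\[
M_2=\int_0^\infty(\zeta_1,\N_1f_*)\,dt,\qquad\zeta_1(t)=\int_t^\infty\U(t',t)^*\N_1^*\zeta(t')\,dt'.
\]
It suffices to make $M_2$ non-zero.

Put $\zeta_2=2i\,r^{-1}\p_rH$. From $r^{-1}\p_r\Delta_4=\Delta_6r^{-1}\p_r$ we get
\[
\N_1^*1=-4i\Delta_6^{-1}(r^{-1}\p_r\Omega_1)=-2\Delta_6\zeta_2=-(\p_t+\Delta_6)\zeta_2 .
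\]
Hence $\zeta_1-\zeta_2$ solves the adjoint equation with source $\N_1^*(\zeta-1)+\N_0^*\zeta_2$. By \eqref{green}, \eqref{zeta1} and \eqref{H}, this source is $O(R^{-3})$ in $L^1(\gamma\,dt;L^\infty)$. Therefore $\gamma\|\zeta_1-\zeta_2\|_\infty\les R^{-3}$, and replacing $\zeta_1$ by $\zeta_2$ changes $M_2$ by $O(R^{-2})$.

Times $t\ge R$ then contribute $O(R^{-2})$, since $\|\zeta_2\|_\infty\les\langle t\rangle^{-3/2}$. For $t\le R$ we may, with exponentially small errors, restrict to $r\ge R/2$ and replace $f_*$ there by $0$ and $\Delta_6^{-1}f_*$ by $-\mathsf m(f_*)/4r^4$. Thus
\[
M_2=\int_0^R\mathsf m(f_*(t))\int_{R/2}^\infty\p_rH\,\Delta_4^3H\,dr\,dt+O(R^{-2}).
\]
Now $\Delta_4^3=\p_r^6+9r^{-1}\p_r^5+\cdots$, where the omitted coefficients are $O(r^{-2})$. The term $\p_rH\,\p_r^6H$ is a derivative. Dominated convergence gives
\[
\lim_{R\to\infty}RM_2=\frac9{2\pi}\int_\R k^6|\hat H_0(k)|^2\int_0^\infty e^{-2k^2t}\,\mathsf m(f_*(t))\,dt\,dk .
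\]
The Laplace transform is non-zero at some $k_0\neq0$. We choose $H_0$ with $|\hat H_0|^2$ concentrated near $\pm k_0$.
\end{proof}

\subsection{The stack}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
Take $\Omega_*$ from Lemma~\ref{lem:ring}, with $(\zeta,f_*)=1$, and take $s_0$ in the given interval. For small $t_0$ put
\[
b=\Omega_*(t_0)x^\perp,\qquad\lambda=\gamma(t_0)^{-1/(s_0+2)}\gtrsim e^{c/t_0},\qquad J=[\lambda^{-1},\lambda].
\]
Below, $o(1)$ refers to $t_0\to0$, and $\Omega,\U$ refer to $V$. By \eqref{adm}, on $J$ the terms $j\ne0$ of $V$ change $\Omega$ and $\mathcal K$ by $O(t_0^{-2}\lambda^{-2})$. The integral of this over $J$ is $o(1)$. Let $T$ be the propagator over $J$ followed by the rescaling $w\mapsto w_{1/\lambda}$. This rescaling multiplies the norm of $Y$ by $\lambda^{-2}$ and that of $Y'$ by $\lambda^{1/2}$.

\smallskip
\textbf{Step 1. The monodromy in $Y$ and $Y'$.}
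On $Y'$, each step in the proof of Lemma~\ref{lem:one} has norm at most $e^{\epsilon\varsigma}$, by Lemmas~\ref{lem:euler} and~\ref{lem:step}. The values of $\varsigma$ add up to $O(1/t_0)$. Hence $\|T\|_{Y'}\le\lambda^{1/2+o(1)}$.

On $Y$, let $\zeta_0=\zeta_E(\cdot/\sqrt{t_0})$. For $\lambda^{-1}\le t\les t_0^2$, Duhamel's formula, \eqref{gamma} and \eqref{rankone} give
\begin{equation}\label{mono}
\U(\lambda,t)=\Gamma(t)\big(f_*(t_0+\lambda)\otimes\zeta_0+o(1)\big),\qquad|\Gamma(t)|\approx\lambda^{s_0+2}.
\end{equation}
The function $\lambda^6f_*(\lambda r,t_0+\lambda)$ is bounded in $Y$, has mass $1+o(1)$, and is concentrated in $r\le\lambda^{-1/4}\ll\sqrt{t_0}$. Its pairing with $\zeta_0$ is therefore $1+o(1)$. So $\lambda^2T/\Gamma(\lambda^{-1})$ is within $o(1)$ of a rank-one projection of bounded norm.

It follows that $T$ has a simple eigenvalue $\beta$ with $|\beta|=\lambda^s$ and $s\to s_0$, and that the rest of its spectrum is $o(|\beta|)$. Let $E$ be the velocity of the Floquet solution. Let $Z$ be the adjoint Floquet solution, normalized so that $Z(\lambda^{-1})=\zeta_0+o(1)$ in $L^\infty$. It is smooth and non-zero at $(0,\lambda^{-1})$. Kato's inequality gives
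\begin{equation}\label{kato}
|Z(t)|\le2\int_t^\infty(-\Delta_6)^{-1}|Z\p_t\Omega|\,dt'.
\end{equation}
In particular, $Z$ vanishes at spatial infinity.

\smallskip
\textbf{Step 2. Proof of (a)--(c).}
On $L^2_\sigma$, $T$ is a contraction plus a compact operator, since $V$ is bounded and decays. Let $w$ be Schwartz, and let $f$ be the mode-two part of its vorticity. By Step 1,
\[
\curl\big(T^nw-\Re(\beta^n(Z,f)E)\big)=O(r_0^n)
\]
in distributions, for some $1<r_0<|\beta|$. We may assume that no $L^2$ eigenvalue has modulus $r_0$. Let $\Pi$ be the finite-rank spectral projection of $T$ in $L^2$ for $\{|z|>r_0\}$. The same bound then holds with $T^n\Pi w$ in place of $T^nw$. An exponential polynomial in $n$ whose bases have modulus above $r_0$, and which is $O(r_0^n)$, vanishes. Hence $\Pi w=\Re((Z,f)E)$.

This proves (a). Part (b) follows from $(Z,f)=\frac1\pi\int Zr^2e^{-2i\theta}\curl w$ and the decay of $Z$. At the end of the proof we rescale so that the time $\lambda^{-1}$ becomes $1$, and normalize $Z$ and $E$.

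The generators for $V$ and $V^\flat$ differ by a bounded operator on $Y$. So the limit in (c) exists in $Y$, and it is asymptotic to $\Re E$ as $t\to0$. Formula \eqref{mono} holds for $V^\flat$ on each period $\lambda^{2j}J$, $j\le0$, after rescaling. By cone invariance, at time $\lambda$ the limit is a non-zero multiple of $f_*(t_0+\lambda)+o(1)$. Its final mass is therefore non-zero, while its initial mass is zero. Integration by parts gives $\frac d{dt}\mathsf m=\frac4{\pi i}\int(V^\flat)^\dagger w^\dagger$, and (c) follows.

\smallskip
\textbf{Step 3. Proof of (d).}
Let $\chi=(Z,\p_t\Omega)$, $n(t)=\|Z\p_t\Omega\|_Y$, and $I=\int_{1/\lambda}^\infty n\,dt$. With constants depending on $t_0$, we have $|Z|\les t^{-1-s/2}$ and $|\p_t\Omega|\les(r^2+t)^{-2}\les t^{-1/2}r^{-3}$. Three iterations of \eqref{kato} give $|Z|\les t^{1/2-s/2}r^{-3}$, so $n$ is finite. Since $n(\lambda^2t)=\lambda^{-s}n(t)$, we have $I\le2\int_Jn<\infty$.

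On $J$ we have $|Z|\les1$ uniformly in $t_0$, and $|Z|\le Ir^{-4}$ by \eqref{kato} and \eqref{green}. By the first bound and \eqref{adm}, the terms $j\le0$ contribute $O(1)$ to $\int_Jn$. By the second, the terms $j\ge1$ contribute $O(It_0^{-2}\lambda^{-2})$ to $n$. Hence $I\les1$, and the terms $j\ne0$ contribute $o(1)$ to $\chi$ on $J$. It follows that
\[
\chi(\lambda^{-1})=(\zeta_E,D)+o(1).
\]
Now let $t=\lambda^{-1}+\varsigma t_0^2$ with $\varsigma=\pi/(2|\Im\Lambda|)$. By \eqref{mono}, $Z(t)$ is a multiple of $\zeta_0$ up to $o(1)$. Pair $Z$ with the solution which equals $\Theta_{t_0}f_E$ at time $\lambda^{-1}$. By Lemma~\ref{lem:step}, the multiple is $e^{-\Lambda\varsigma}+o(1)$. Thus $\chi(t)/\chi(\lambda^{-1})\to e^{-\Lambda\varsigma}\notin\R$.

Finally, the curl of $Ax\cdot\nabla V^\flat+AV^\flat$ is $\Re(r^2e^{2i\theta}\E_A\p_t\Omega^\flat)$. Since $|Z|\les t^{1-s/2}r^{-4}$, replacing $\Omega^\flat$ by $\Omega$ produces the error stated in (d).
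\end{proof}

\section{A priori estimates}\label{sec:apriori}

\begin{lemma}\label{lem:apriori}
If $\|u_0\|_\D+\|W\|\le M$, then every solution satisfies $\|u(t)-e^{t\Delta}u_0\|_2\le C(M)$ on $(0,1]$.
\end{lemma}

\begin{proof}
Constants may depend on $M$. The field $\mathcal Y=\int_0^te^{(t-t')\Delta}dW$, defined by integration by parts, is bounded in $H^5$. For $n=0,1$ we have
\[
|\nabla^ne^{t\Delta}u_0|\les(|x|+\sqrt t)^{-1-n},\qquad|e^{t\Delta}u_0-u_0|\les\sqrt t\,|x|^{-2}.
\]
Let $w=u-e^{t\Delta}u_0-\mathcal Y$ and $N=\sup\|w(t)\|_2<\infty$. Suppose that $N$ is large, and pick $T$ with $\|w(T)\|_2\ge N/2$. Let $P_{\le R}$ be the Fourier cutoff to frequencies at most $R$. Duhamel's formula gives
\begin{equation}\label{low}
\|P_{\le R}w(t)\|_2\les R^2tN^2+R\sqrt t\,N .
\end{equation}
The field $v=u-e^{(t+T)\Delta}u_0-\mathcal Y$ satisfies
\begin{equation}\label{en}
\frac d{dt}\|v\|_2^2+2\|\nabla v\|_2^2\les T^{-1}(\|v\|_2^2+1)\qquad\text{on }(0,T].
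\end{equation}
Moreover, $\|v-w\|_2^2\les\log(2+T/t)$ and $\|\nabla(v-w)\|_2^2\les1/t$.

Let $t_1=T\exp(-N^{3/2})$. On $[t_1,T]$ we have $\|v-w\|_2\les N^{3/4}$, so \eqref{en} forces $\|w(t)\|_2\gtrsim N$ there. Take $R^2=c/(tN)$ in \eqref{low}, with $c$ small. This gives $\|\nabla w\|_2^2\gtrsim N/t$, and hence $\|\nabla v\|_2^2\gtrsim N/t$. Integrating \eqref{en} over $[t_1,T]$, we find $N^{5/2}\les N^2$.
\end{proof}

The next lemma bounds what a disturbance of size $\rho$ can send to unit scale.

\begin{lemma}\label{lem:gap}
Let $\|U\|_{L^\infty(0,1;W^{2,\infty})}\le M$. Let $y\in L^2(\R^2\times(0,1))$ solve \eqref{NSU}, in the Leray class for $t>0$, with datum $\nabla^\perp\psi$ attained in $H^{-3}$. Put $I(t)=\|\psi\|_1+\int_0^t\|y\|_2^2$. Then
\begin{equation}\label{I}
I(1)\le I(t)\exp\big(C(M)\|y(t)\|_2\big),\qquad0<t\le1 .
\end{equation}
If $I(\rho^2)\le N\rho^2$ for some $\rho\le1$, then $I(1)\le C\rho^2$ and $\|y(t)\|_2\le C\rho^2/t$ on $[\rho^2,1]$, where $C=C(M,N)$.
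\end{lemma}

\begin{proof}
If $\varphi$ solves the adjoint equation $-\p_t\varphi=\Delta\varphi+\PP((\nabla\varphi+\nabla\varphi^T)U)$, then
\begin{equation}\label{dual}
\langle\varphi(t),y(t)\rangle=-\int\psi\curl\varphi(0)+\int_0^t\!\!\int\nabla\varphi:y\otimes y .
\end{equation}
The adjoint flow is bounded on $H^1$ and on $H^3$, and $\|\nabla\varphi\|_\infty^2\les\|\varphi\|_{H^1}\|\varphi\|_{H^3}$. Hence $\|P_{\le R}y(t)\|_2\le CR^2I(t)$ for $R\ge1$.

Put $n=\|y\|_2$. If $n\ge2CI$, the choice $R^2=n/(2CI)$ gives $\|\nabla y\|_2^2\ge cn^3/I$. In all cases, then, $\|\nabla y\|_2^2\ge cn^3/I-Cn^2$. The energy inequality becomes
\[
\dot n\le-cn^2/I+Cn=-c\,\dot I/I+Cn .
\]
This proves \eqref{I}. For the last claim, apply \eqref{I} at a time $t\le\rho^2/2$ where $n^2\le2N$. Then integrate $\dot n\le-c\rho^{-2}n^2+Cn$.
\end{proof}

\section{Propagation through a tower}\label{sec:tower}

We work in units where the outer scale of the tower is one. Let $v$ solve \eqref{NSU} with $\|U\|_{L^\infty(0,T;W^{1,\infty})}\le M$. We follow the trajectory $\dot X=U(X,t)$, $X(0)=0$. For a parameter $\ell\ge0$ we put
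\begin{equation}\label{frame}
A=U(X+\cdot\,,t)-U(X,t),\qquad w(\ell^2+t)=v(X+\cdot\,,t)-V^\flat(\ell^2+t).
\end{equation}
In the shifted time variable,
\begin{equation}\label{w}
\p_tw-\Delta w+\PP(V\cdot\nabla w+w\cdot\nabla V)=\F-\PP\div(B\otimes w+w\otimes B+w\otimes w).
\end{equation}
Here $B=A+V^\flat-V$ is bounded. By \eqref{tower}, for $t\le1$,
\begin{equation}\label{force}
\F=-\PP(A\cdot\nabla V^\flat+V^\flat\cdot\nabla A),\qquad\|\F(t)\|_2\les M\log^{1/2}(2+1/t).
\end{equation}

\begin{lemma}\label{lem:nl}
Let $0<t'<t\le1$, and put
\[
m=t'^{-s/2}\|w(t')\|_2+\int_{t'}^t\varsigma^{-s/2}\|\F(\varsigma)\|_2\,d\varsigma,\qquad\delta=\|B\|_\infty\sqrt t+mt^{s/2}.
\]
If $\delta$ is small enough, then
\[
\Big\|w(t)-S(t,t')w(t')-\int_{t'}^tS(t,\varsigma)\F(\varsigma)\,d\varsigma\Big\|_2\les\delta\,m\,t^{s/2}.
\]
Two such solutions with the same $B$ and $\F$ satisfy
\[
\|(w-\tilde w)(t)\|_2\les(t/t')^{s/2}\|(w-\tilde w)(t')\|_2 .
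\]
The fields may be complex, and $\F$ may contain a Dirac mass in time.
\end{lemma}

\begin{proof}
On a dyadic interval $[\varsigma,2\varsigma]$ let $n=\|w(\varsigma)\|_2+\int_\varsigma^{2\varsigma}\|\F\|_2$. We use the energy estimate, the bound $\|\nabla V\|_\infty\les1/\varsigma$, and Ladyzhenskaya's inequality. They show that the last term of \eqref{w} changes the solution by $O(\delta_\varsigma n)$, provided that $\delta_\varsigma=\|B\|_\infty\sqrt\varsigma+n$ is small. It changes the difference of two solutions by a relative amount $O(\delta_\varsigma)$.

By \eqref{floquet}, $\|S(t,\varsigma)\|\les(t/\varsigma)^{s/2}$. The discrete Duhamel formula and induction give $n\les m\varsigma^{s/2}$, and hence $\sum\delta_\varsigma\les\delta$. Both claims follow from the discrete Gr\"onwall inequality.
\end{proof}

For $z\in\C$ let $\err(t)=t^{-s/2}\|w(t)-\Re(zE(t))\|_2$. Suppose that $|z|\le R$ and $t\le t(R,M)$. As long as the bracket below is at most one, Lemma~\ref{lem:nl} gives
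\begin{equation}\label{err}
\err(t)\le C\Big[\err(t')+\int_{t'}^t\varsigma^{-s/2}\|\F\|_2\,d\varsigma\Big]+C(R,M)\sqrt t .
\end{equation}

\begin{lemma}\label{lem:family}
Suppose that the tower is the relay, or that $U=0$. For each $z\in\C$ there is a solution $v^z[U]$ of \eqref{NSU} with datum $V^\flat(0)$ such that, with $\ell=0$,
\[
\err(t)\le C(R,M)\,t^\vartheta\qquad\text{for }|z|\le R,\ t\le t(R,M).
\]
Moreover, let $v_k$ solve \eqref{NSU} with ambient flows $U_k$ bounded in $L^\infty(0,T;W^{1,\infty})$, and let $U_k-U_k'\to0$ in that space. For the antenna, assume that $U_k'=0$. Suppose that $z_k$ is bounded, that $\ell_k\to0$, and that
\begin{equation}\label{crit}
\lim_{t\to0}\limsup_{k\to\infty}\Big(\err_k(\ell_k^2+t)+\int_0^t\|v_k\|_2^2\Big)=0 .
\end{equation}
Then $v_k-v^{z_k}[U_k']\to0$ in $L^2(\R^2\times(0,T))$.
\end{lemma}

\begin{proof}
Under the first assumption, $\int_0^t\varsigma^{-s/2}\|\F\|_2\les t^\vartheta$ by \eqref{force}. Solve \eqref{w} with $w(t')=\Re(zE(t'))$. By \eqref{err} and the difference estimate, these solutions form a Cauchy family as $t'\to0$. Their limit extends to all times by the 2D theory.

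For the second claim, fix a small $t'$. Let $\tilde v_k$ solve \eqref{NSU} with ambient flow $U_k'$ and $\tilde v_k(t')=v_k(t')$. Then $\tilde v_k-v_k\to0$ in $C([t',T];L^2)$. At the fixed time $t'$, replacing $\ell_k$ by $0$ and the trajectory of $U_k$ by that of $U_k'$ changes $\err_k$ by $o(1)$. We apply the difference estimate up to time $t(R,M)$, and ordinary $L^2$ stability afterwards. This gives
\[
\sup_{[t',T]}\|\tilde v_k-v^{z_k}[U_k']\|_2\le C\big(\err_k(\ell_k^2+t')+t'^{\vartheta}\big)+o(1),
\]
with $C$ independent of $t'$. Let $k\to\infty$ and then $t'\to0$.
\end{proof}

The family of a configuration $(a,h,\iota)$ is now defined by
\[
u^z[W]=U+\big(v^{\iota(z)}[U_{1/h}]\big)_h,\qquad U=U[a,W].
\]
These are solutions, since $|X|\les t$ and $\|\nabla V^\flat(t)\|_2\les t^{-1/2}$. Injectivity and uniform continuity follow from Lemma~\ref{lem:family}.

For either tower, write $v^z=v^z[0]$ and define its \emph{response}
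\[
F(z)=\frac2{\pi i}\int_0^\infty\!\!\int\big((v^z)^\dagger\big)^2dx\,dt .
\]

\begin{lemma}\label{lem:F}
$F$ is $C^1$, and $F(z)=z\,g(|z|)$ with $g(0)\ne0$ and $g(r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
For $U=0$, Lemma~\ref{lem:gap} holds on $(0,\infty)$ by scaling. Hence $\|v^z(t)\|_2\les1/t$ for $t\ge1$, locally uniformly in $z$.

For small $t$, the approximations in Lemma~\ref{lem:family} extend holomorphically in $(\Re z,\Im z)$. So $v^z$ is smooth in $z$, and a derivative $v'$ with respect to $z$ is $O(t^{s/2})$ near $t=0$. Since $\int_1^\infty\|\nabla v^z\|_2^2<\infty$, the energy estimate bounds $\|v'\|_2$ for all time. Duhamel's formula then gives $|\hat v'(k,t)|\les|k|\log(2+t)$, and Fourier splitting gives $\|v'(t)\|_2\les t^{-1}\log(2+t)$. Thus $F$ is $C^1$.

A rotation of the plane multiplies $z$ and $F$ by the same phase, so $F(z)=zg(|z|)$. Proposition~\ref{prop:V}(c) says that $g(0)\ne0$.

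For large $|z|$, Lemma~\ref{lem:nl} gives $\|v^z-V^\flat\|_2\le1$ up to the time $t=c|z|^{-2/s}$. At that time $\|v^z\|_2^2\les\log|z|$ and $I\les1$. By \eqref{I},
\[
|F(z)|\les\exp\big(C\sqrt{\log|z|}\big)=o(|z|).\qedhere
\]
\end{proof}

We now pass to finite towers. Let $\ell=\lambda^{-k}$ with $k\to\infty$; all objects below may depend on $k$. Suppose that $U$ is a regular solution bounded in $C([0,T];W^{4,4})$, with datum $a$ and a path bounded in $W^{5,4}$. Let $U^+$ be the regular solution with datum $a+V^\flat(\ell^2)$ and the same path. Rescaling by $1/\ell$ multiplies $L^4$ norms by $\ell^{1/2}$. Hence
\begin{equation}\label{tip}
U^+_{1/\ell}\longrightarrow V(1+\cdot)\qquad\text{in }C([0,1];W^{4,4}).
\end{equation}
Let $u$ be another solution with this path, and put $y=(u-U^+)_{1/\ell}$. Assume that
\begin{equation}\label{hyp}
\rho^2\approx\ell^s,\qquad I(\rho^2)\le N\rho^2,
\end{equation}
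where $I$ is the functional of Lemma~\ref{lem:gap} for $y$. By that lemma and \eqref{tip}, the \emph{input}
\begin{equation}\label{input}
\mathsf q=\rho^{-2}\langle\phi(2),y(1)\rangle\quad\text{satisfies}\quad|\mathsf q|\le C(N)
\end{equation}
for large $k$.

\begin{lemma}\label{lem:pass}
In this setting the following hold.
\begin{enumerate}[label=(\alph*)]
\item If the tower is the relay, then $u-U-v^{z}[U]\to0$ in $L^2(\R^2\times(0,T))$, where $z=\beta^k\rho^2\mathsf q$.
\item Suppose that $y(0)=(\nabla^\perp\psi)_\rho+\rho^2\varphi$, where $\psi$ converges in $L^1$ to a radial function and $\varphi$ is a bounded seed. Suppose also that $y_{1/\rho}-v^{z'}\to0$ in $L^2(\R^2\times(0,1))$, where $z'$ is bounded and $v^{z'}$ belongs to either tower. Then, with the response $F$ of that tower,
\[
\mathsf q=F(z')+\langle\phi(1),\varphi\rangle+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
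(a) Let $v$ equal $U^+-U$ before time $\ell^2$ and $u-U$ afterwards. Then $w$ in \eqref{frame} starts from zero at the shifted time $\ell^2$. At the shifted time $2\ell^2$ it receives the impulse $y(1)_\ell$, translated by $X=o(\ell)$. This impulse has norm $O(\ell^s)$. Since $\phi(2\ell^2)=\beta^k\phi(2)_\ell$, its pairing with $\phi(2\ell^2)$ is $z+o(1)$.

By Lemma~\ref{lem:nl}, \eqref{floquet} and \eqref{force}, we get $\err(\ell^2+\ell)\to0$. Then \eqref{err} gives the first part of \eqref{crit}. The second part follows from $I(1)\les\rho^2$ and $\|v\|_2^2\les\log(2+1/t)$. Now apply Lemma~\ref{lem:family}.

(b) Use \eqref{dual} with the adjoint solution that equals $\phi(2)$ at time $1$. By \eqref{tip}, it converges to $\phi(1+\cdot)$ in $C([0,1];H^3)$. Since $\phi$ annihilates radial fields, the datum contributes $\langle\phi(1),\varphi\rangle+o(1)$ to $\mathsf q$.

The ambient flow of $y_{1/\rho}$ tends to zero. So $y_{1/\rho}-v^{z'}\to0$ in $L^2$ on every bounded time interval. By the bound $C/t$ of Lemma~\ref{lem:gap}, this holds on $(0,\rho^{-2})$ as well. Finally, Proposition~\ref{prop:V}(b) gives $\nabla\phi(0,1):v\otimes v=\frac2{\pi i}(v^\dagger)^2$.
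\end{proof}

\section{Folding the signal and detecting the noise}\label{sec:key}

The convergence statements of Section~\ref{sec:tower} hold along arbitrary sequences. They are therefore uniform over the parameters, paths and solutions considered below.

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
Call a continuous map $\mathsf g:\C\to\C$ \emph{realizable} if the proposition holds with $\mathsf g(z)$ in place of $\cos(K\Re z)$. Invertible complex affine maps are realizable, by a change of $\iota$. Realizable maps are closed under composition, by refining twice. They are closed under locally uniform limits, by the uniform continuity of $u^z[W]$.

\smallskip
\textbf{Step 1. The response $F$ of the relay is realizable.}
Rescale so that $h=1$, and write $\iota(z)=\alpha z+\alpha'$. For large $k$ put $\ell=\lambda^{-k}$ and $\rho^2=|\alpha|\ell^s$. Then $\omega=\alpha/(\beta^k\rho^2)$ has modulus one. Choose the bounded seed $\varphi$ with $\beta^k\rho^2\langle\phi(1),\varphi\rangle=\alpha'$, and set
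\[
\tilde a=a+V^\flat(\ell^2)+(\rho^2\varphi)_\ell,\qquad\tilde h=\rho\ell,\qquad\tilde\iota(z)=\omega z .
\]
Up to time $\ell^2$, the seed changes $U^+$ by $O(\rho^2)$ in $L^2$ and does not affect \eqref{tip}. In units of $\tilde h$, the ambient flow of the new relay therefore tends to zero. By Lemma~\ref{lem:family}, the solution $u=\tilde u^z[W]$ satisfies \eqref{hyp} and the hypotheses of Lemma~\ref{lem:pass}(b), with $z'=\omega z$. Hence
\[
\beta^k\rho^2\mathsf q=\alpha F(z)+\alpha'+o(1)=\iota(F(z))+o(1).
\]
Lemma~\ref{lem:pass}(a) gives $d(\tilde u^z[W],u^{F(z)}[W])\to0$.

\smallskip
\textbf{Step 2. From $F$ to the cosine.}
Consider $r\Re(g'/g)$ on the maximal interval $[0,r_*)$ on which $g\ne0$. It is continuous and vanishes at $0$. It is not identically zero, because $|g|\to0$ as $r\to r_*$. Choose $r$ at which its value $\varsigma$ satisfies $0<|\varsigma|<1$.

The derivative of $F/g(r)$ at $r$ is realizable, being a limit of difference quotients. In the basis $1,i$ it is triangular, with eigenvalues $1+\varsigma$ and $1$. Its normalized powers converge to a real-linear map of rank one. Composing with complex multiplications, we see that $z\mapsto\Re z$ is realizable. Next, for real $x$,
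\[
\Re\frac{F(r+ix)}{g(r)}=r+\frac\varsigma{2r}x^2+o(x^2).
\]
So $(\Re z)^2$ is realizable, and hence so is $\mathsf t(z)=2(\Re z)^2-1$. Finally,
\[
\cos(K\Re z)=\lim_{n\to\infty}\mathsf t^{\circ n}\Big(1-\frac{K^2(\Re z)^2}{2\cdot4^n}\Big)
\]
locally uniformly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ant}]
We append a relay block and then an antenna block, both without seeds. In this proof, objects belonging to the relay carry the index $1$, and $\lambda,\beta,s,\phi,V^\flat,F,g$ belong to the antenna. The given configuration is $(a,h_1,\iota)$. Write $\iota(z)=\alpha z+\alpha'$. We may assume that $\iota=\mathrm{id}$. Indeed, $\iota$ is the locally uniform limit of the maps $z\mapsto\iota(F_1(\epsilon z)/(\epsilon g_1(0)))$ as $\epsilon\to0$. Step 1 above realizes such a map by a refinement whose parametrization is linear. A linear factor $\alpha$ is then absorbed by multiplying $\rho_1^2$ below by $|\alpha|$ and dividing the expression for $\kappa$ by $\alpha$.

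\smallskip
\textbf{Step 1. Choice of scales.}
Fix a small $\sigma_0>0$, and let $k_1\to\infty$. Put
\[
\ell_1=\lambda_1^{-k_1},\qquad\rho_1^2=\frac{\ell_1^{s_1}}{\sigma_0|g(0)|},\qquad h=\rho_1\ell_1h_1 .
\]
The relay block has scales $h_1$ and $\ell_1h_1$. The antenna block has scales $h$ and $\ell h$, where $\ell=\lambda^{-k}$. We put
\[
\tau=(\ell h)^2,\qquad\rho^2=\tau^{3/2},\qquad\sigma=\beta^k\rho^2,\qquad\tilde h=\rho\ell h,\qquad\kappa=\beta_1^{k_1}\rho_1^2\,g(0)\,\sigma .
\]
Since $|\sigma|=\ell^{3-s}h^3$, there is a least $k$ with $|\sigma|\ge\sigma_0$, and we take this $k$. Then $\ell\approx h^{3/(s-3)}\to0$ and $\rho^2\approx\ell^s$. Also $|\kappa|=|\sigma|/\sigma_0\in[1,\lambda]$.

\smallskip
\textbf{Step 2. The input of the antenna.}
Let $u$ be as in (i), and let $U^+=U[\tilde a,W]$. Apply Lemma~\ref{lem:apriori} to $u$ and to $U^+$. This gives
\[
\|(u-U^+)(t)\|_2^2\le C(N)\log(2+\tilde h^2/t).
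\]
The stream function of $c$ has $L^1$ norm at most $CN\tilde h^2$. So \eqref{hyp} holds, with a constant depending only on $N$. Define $q(u)=\kappa\mathsf q$ by \eqref{input}. Then $|q(u)|\le C(N)$ for large $k_1$. Since $|\chi(1+t)|\les\langle t\rangle^{-1.7}$, we also have $|\xi|\les N$. This defines $R(N)$.

Fix $r_0>0$ so small that
\[
\Phi(x)=\Re\big(|g_1(0)|F_1(r_0x)/g_1(0)\big)
\]
has positive derivative on $[-1,1]$. Let $\tilde\iota(z)=r_0\omega z$, where $|\omega|=1$ and $\omega\kappa g_1(0)>0$. By Lemmas~\ref{lem:family} and~\ref{lem:pass}(b),
\[
q(\tilde u^x[W])=\kappa\omega F_1(r_0x)+o(1).
\]
This proves (ii).

\smallskip
\textbf{Step 3. Passage through the antenna.}
Work in units of $h$. Let $U$ be the regular solution whose datum $a'$ consists of $a$ and the relay block. By \eqref{tip} for the relay, $U\to0$ in $C([0,1];W^{4,4})$. The path is now $W'=W_{1/h}$. The equation gives $U=a'+W'+O(t)$ in $W^{1,\infty}$. Also $|X|\les t$ and $a'(0)=0$. Therefore the field $A$ in \eqref{frame} is
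\[
A=a'+\nabla W'(0,t)\,x+A',\qquad A'(0,t)=0,\qquad|\nabla A'|\les t+|x|\,h\,n(t),
\]
where $n(t)=h^2\|W(h^2t)\|_{H^6}$.

The radial part of $a'$ does not contribute to $\F$, because the product terms of radial fields are gradients. The seeds in $a'$ are supported in $|x|\gtrsim1/h$. By \eqref{tower}, they contribute $O(h^m)$ for every $m$. Let $\F_0$ be the contribution of $\nabla W'(0,t)x$. At the shifted time $\ell^2+t$,
\[
\|\F_0\|_2\les|\log\ell|^{1/2}n(t),\qquad\|\F-\F_0\|_2\les t\log^{1/2}(2+1/t)+h\,n(t)+h^m .
\]
For $W\in\mathcal G(N,\tau)$, the substitution $t=\ell^2t'$ gives
\begin{equation}\label{weight}
(\ell^2+t)^{-s/2}n(t)\,dt\les N|\sigma|\langle t'\rangle^{-1.1}dt'.
\end{equation}
Since $s<4$ and $\ell$ is comparable to a power of $h$, it follows that
\begin{equation}\label{rest}
\int_{\ell^2}^t\varsigma^{-s/2}\|\F-\F_0\|_2\,d\varsigma+\int_{\ell^2+\ell}^t\varsigma^{-s/2}\|\F_0\|_2\,d\varsigma\les t^{1/10}+o(1).
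\end{equation}
By Proposition~\ref{prop:V}(d) and $\chi(\ell^2t)=\beta^k\chi(t)$,
\[
\int_{\ell^2}^{\ell^2+\ell}\langle\phi,\F_0\rangle\,dt=\frac\sigma\kappa\,\xi'+o(1),\qquad\xi'=-\kappa\int_0^{1/\ell}\chi(1+t)\frac{\E(\tau t)}{\sqrt\tau}\,dt .
\]

Now repeat the proof of Lemma~\ref{lem:pass}(a) with $z=\sigma(q+\xi')/\kappa$. On $[\ell^2,\ell^2+\ell]$, Lemma~\ref{lem:nl} applies with $m\les|\log\ell|^{1/2}$ and $\delta\les\ell^{1/2}$. By \eqref{weight} and \eqref{rest}, the remainder in \eqref{floquet} contributes $o(1)$ to $\err$. So $\err(\ell^2+\ell)\to0$. Then \eqref{err} and \eqref{rest} give \eqref{crit}, and Lemma~\ref{lem:family} yields
\[
u-U-v^z\to0\qquad\text{in }L^2(\R^2\times(0,1)).
\]

\smallskip
\textbf{Step 4. Passage through the relay.}
In units of $h$, the stream function of $(u-U)(0)$ converges in $L^1$ to that of $V^\flat(0)$. By Step 3, both parts of Lemma~\ref{lem:pass} apply to the relay block. They give $d(u,u^{z_1}[W])\to0$, where
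\[
z_1=\beta_1^{k_1}\rho_1^2F(z)=(q+\xi')\,\frac{g(\sigma_0|q+\xi'|)}{g(0)} .
\]
For $L\le1/\ell$ we have $|\xi'-\xi|\les NL^{-1/10}$. To obtain (i), choose $\sigma_0$ small, then $L$ large, and finally $k_1$ large. The conditions on $\tau$ hold because $\tau\to0$.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2} and Corollary~\ref{cor}]
Let $\varpi$ be the arcsine law on $[-1,1]$, that is, the law of the cosine of a uniform angle. Let $\mathsf X$ have law $\varpi$ and be independent of everything else.

\smallskip
\textbf{Step 1. Construction of the datum.}
Start from the configuration $(0,1,\mathrm{id})$, and put $N_n=N_0+n$. Suppose that the $n$th configuration $(a_n,h_n,\iota_n)$ has been built, with family $u_n^z$. Let $\mu_n=\Law(u_n^{\mathsf X}[0])$. This measure has no atoms, and its support is the arc $\{u_n^x[0]:|x|\le1\}$. We make the following choices in order, omitting the conditions which involve $n-1$ when $n=1$.
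\begin{enumerate}
\item Choose $\alpha_n\le2^{-n}$ so small that every probability measure within $7\alpha_n$ of $\mu_n$ has atoms of mass at most $1/n$, and charges every ball of radius $1/n$ centered on this arc.
\item Choose $\delta_n$ so that $3C_0K_{n-1}\|\Phi'\|_\infty\delta_n\le\delta_{n-1}$. We also require that, for $\|W\|\le2N_n$, the map $x\mapsto u_n^x[W]$ send laws on $[-1,1]$ at distance at most $\delta_n$ to laws at distance at most $\alpha_n$.
\item Choose $K_n\ge n/\delta_n$ so that
\[
\mathsf W\big(\Law\cos(K\Phi(\mathsf X)+t),\varpi\big)\le\delta_n/3\qquad\text{for all }K\ge K_n,\ t\in\R .
\]
This is possible by the Riemann--Lebesgue lemma, since $\Phi(\mathsf X)$ has a density.
\item Choose $\eta_n\le\min(\alpha_n,\ \delta_n/6K_n,\ \tau_{n-1}/L_{n-1})$ so small that, for $|x|\le1$ and $\|W\|\le N_n$,
\begin{align*}
\|W-W'\|\le\eta_n&\ \Longrightarrow\ d(u_n^x[W],u_n^x[W'])\le\alpha_n,\\
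d(u,u_n^x[W])\le2\eta_n&\ \Longrightarrow\ |q_{n-1}(u)-q_{n-1}(u_n^x[W])|\le\eta_{n-1}.
\end{align*}
Here $u$ is any solution with path $W$. The second implication follows from $L^2$ stability on $[\tau_{n-1}/2,\tau_{n-1}]$.
\item Apply Proposition~\ref{prop:fold} with $K_n,R(N_n),N_n,\eta_n$. Apply Proposition~\ref{prop:ant} to the result, with $N_n,\eta_n$. This gives the next configuration, together with $L_n,\tau_n,\kappa_n,q_n,\xi_n$.
\end{enumerate}

Let $u_0=\lim a_n$. It satisfies \eqref{u0}, and \eqref{blocks} holds for $u_0-a_n$ at the scale $h_n$. Let $\mathcal G_n=\mathcal G(N_n,\tau_n)$. For any solution $u$ with datum $u_0$, put
\[
x_n=\cos\big(K_n\Re(q_n(u)+\xi_n)\big).
\]
The two propositions and choice (4) give
\begin{align}
d(u,u_n^{x_n}[W])&\le2\eta_n&&\text{if }W\in\mathcal G_n,\label{A}\\
\big|\Re q_n(u)-|\kappa_n|\Phi(x_{n+1})\big|&\le2\eta_n&&\text{if }W\in\mathcal G_n\cap\mathcal G_{n+1}.\label{B}
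\end{align}

\smallskip
\textbf{Step 2. Existence.}
Let $u^\delta$ be the Leray solutions with data $u_0^\delta$ as in Corollary~\ref{cor}. They are adapted to $W$. By Lemma~\ref{lem:apriori}, the energy estimate and the Aubin--Lions lemma, their laws are tight in $L^2(0,1;L^2_{\rm loc})\cap C([0,1];H^{-4}_{\rm loc})$. Any limit point of $\Law(u^\delta,W)$ is carried by solutions. The independence of the increments of $W$ from the past passes to the limit, as in \cite{FG}. So every limit point is the law of a random solution.

\smallskip
\textbf{Step 3. The law of $x_n$.}
Let $(u,W)$ be any random solution, with filtration $\mathscr F_t$ and straining noise. Let $p_n$ be the probability that $W\notin\bigcap_{j\ge n}\mathcal G_j$. Brownian scaling and Doob's inequality on dyadic intervals give
\begin{equation}\label{pn}
p_n\les\mathbb E\|W(1)\|_{H^6}^2\sum_{j\ge n}N_j^{-2}.
\end{equation}

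Fix $m>n$, and put $\hat x_m=x_m$. For $j<m$ define
\[
\hat x_j=\cos\big(K_j(\hat q_j+\Re\xi_j)\big),
\]
where $\hat q_j$ is the point nearest to $\Re q_j(u)$ in the closed interval of radius $2\eta_j$ around $|\kappa_j|\Phi(\hat x_{j+1})$. By \eqref{B}, $\hat x_n=x_n$ when $W\in\bigcap_{j\ge n}\mathcal G_j$. Each $\hat x_j$ is $\mathscr F_{L_j\tau_j}$--measurable. We claim that, for large $m$,
\begin{equation}\label{law}
\mathsf W(\Law\hat x_j,\varpi)\le\delta_j,\qquad n\le j\le m .
\end{equation}

Consider first $j=m$. Conditionally on $\mathscr F_{\tau_m}$, the variable $\Re(q_m+\xi_m)$ is Gaussian. Its variance is that of
\[
\Re\int_1^{L_m}\kappa_m\Big(\int_t^{L_m}\chi(1+t')\,dt'\Big)d\E'(t),
\]
where $\E'$ is a planar Brownian motion with the non-zero covariance of $\E$. The values of $\chi$ on every half-line span $\C$ over $\R$. Since $|\kappa_m|\ge1$ and $L_m\to\infty$, compactness of the unit circle bounds this variance from below for large $m$. Hence $K_m\Re(q_m+\xi_m)$ is uniform modulo $2\pi$, up to $O(1/K_m)$ in total variation. As $K_m\delta_m\ge m$, this proves \eqref{law} for $j=m$.

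For $j<m$, the variable $\xi_j$ depends only on increments of $W$ after the time $\tau_j/L_j\ge L_{j+1}\tau_{j+1}$. It is therefore independent of $\hat x_{j+1}$. Replace $\hat q_j$ by $|\kappa_j|\Phi(\hat x_{j+1})$, and then $\hat x_{j+1}$ by $\mathsf X$. By downward induction,
\[
\mathsf W(\Law\hat x_j,\varpi)\le2K_j\eta_j+C_0K_j\|\Phi'\|_\infty\delta_{j+1}+\delta_j/3\le\delta_j .
\]
Here we took $K_j$ large enough that $C_0K_j\|\Phi'\|_\infty\ge1$, as we may. This proves \eqref{law}.

\smallskip
\textbf{Step 4. Uniqueness in law.}
Let $W^n(t)=W(t)-W(\min(t,L_n\tau_n))$. This path is independent of $\hat x_n$, and $\|W-W^n\|\le\eta_n$ on $\mathcal G_n$. Compare in turn the four pairs
\[
(u,W),\qquad(u_n^{\hat x_n}[W^n],W^n),\qquad(u_n^{\mathsf X}[W^n],W^n),\qquad(u_n^{\mathsf X}[W],W).
\]
By \eqref{A}, \eqref{law} and choices (2) and (4),
\begin{equation}\label{main}
\mathsf W\big(\Law(u,W),\Law(u_n^{\mathsf X}[W],W)\big)\le7\alpha_n+3p_n .
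\end{equation}
The second law depends only on the covariance of $W$, and the right side tends to zero as $n\to\infty$. This proves Theorem~\ref{thm1}. With Step 2, it also proves that the inner limit in Corollary~\ref{cor} exists.

\smallskip
\textbf{Step 5. The zero-noise limit.}
Replace $W$ by $\ve W$. Then $p_n\les\ve^2$ by \eqref{pn}, and $u_n^{\mathsf X}[\ve W]\to u_n^{\mathsf X}[0]$. So \eqref{main} gives
\[
\limsup_{\ve\to0}\mathsf W(\Law u^\ve,\mu_n)\le7\alpha_n\qquad\text{for every }n .
\]
Hence $(\mu_n)$ is a Cauchy sequence. Its limit $\mu$ does not depend on the noise, $\mathsf W(\mu,\mu_n)\le7\alpha_n$, and $\Law u^\ve\to\mu$. This proves Theorem~\ref{thm2}(i) and Corollary~\ref{cor}.

By choice (1), $\mu$ has no atoms, and the $n$th arc lies within $1/n$ of its support. By \eqref{A}, every solution with $W=0$ lies within $2\eta_n$ of the $n$th arc. So all these solutions belong to the support of $\mu$. Conversely, every point of the support is a limit of solutions $u_n^{y_n}[0]$. Their data are bounded in $\D$ and converge to $u_0$ in $L^1$. By Lemma~\ref{lem:apriori}, the limit is a solution with datum $u_0$. The support is thus the whole solution set. It is a closed Hausdorff limit of arcs, and therefore compact and connected.
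\end{proof}

\end{document}
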